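\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\uh}{u_{\mathrm{hi}}}

\begin{document}
\title[Scattering without symmetry]{Scattering for the nonradial intercritical wave equation in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove large data scattering for the defocusing, energy-subcritical wave equation in dimensions $d\ge4$, with no symmetry, no spatial weights and no a priori bound. The data have critical regularity $s_c$, where $\frac{3d+4}{4d+4}<s_c<1$, and their low frequencies lie in $\dot H^{1/2}\times\dot H^{-1/2}$. In particular, for these powers every finite energy solution with data in $\dot H^{1/2}\times\dot H^{-1/2}$ scatters in the energy space.
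\end{abstract}

\section{Introduction}
We study the long time behavior of real solutions to
\begin{equation}\label{nlw}
u_{tt}-\Delta u+|u|^{p-1}u=0,\qquad u[0]=(u_0,u_1),\qquad u:\R\times\R^d\to\R,
\end{equation}
when $d\ge4$. Here $u[t]=(u(t),u_t(t))$. Set
\[
\cH^\sigma=\dot H^\sigma\times\dot H^{\sigma-1},\qquad s_c=\frac d2-\frac2{p-1},\qquad q=\frac{(d+1)(p-1)}2 .
\]
The conformal power has $s_c=\frac12$ and the energy-critical power has $s_c=1$. Dodson \cite{D4,D5} proved that all radial data in $\cH^{s_c}$ scatter when $\frac12\le s_c<1$. We remove the symmetry assumption in the upper part of this range.

\begin{theorem}\label{main}
Let $d\ge4$ and $\frac{3d+4}{4d+4}<s_c<1$. For every $(u_0,u_1)\in\cH^{s_c}\cap\cH^{1/2}$ the solution to \eqref{nlw} is global, and
\[
\|u\|_{L^q_{t,x}(\R\times\R^d)}<\infty .
\]
It scatters in $\cH^\sigma$ for every $\sigma\in[\frac12,1]$ such that $(u_0,u_1)\in\cH^\sigma$.
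\end{theorem}

\begin{definition}
A solution is a function with $u[\cdot]\in C_t\cH^{s_c}$ and $u\in L^q_{t,\mathrm{loc}}L^q_x$ that obeys the Duhamel formula. It scatters in $\cH^\sigma$ if there are free waves $u^\pm$ such that $\|u[t]-u^\pm[t]\|_{\cH^\sigma}\to0$ as $t\to\pm\infty$.
\end{definition}

The theorem covers $\frac45<s_c<1$ in every dimension $d\ge4$. The regularity is sharp: the $\cH^{s_c}$ norm is invariant under the scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$, and \eqref{nlw} is ill-posed below $s_c$, see \cite{LS}. The $\cH^{1/2}$ condition is translation invariant and restricts only the low frequencies. It holds for all data in $\cH^{s_c}\cap(L^2\times\dot H^{-1})$. Taking $\sigma=1$ gives scattering in the energy space for all data in $\cH^1\cap\cH^{1/2}$.

\begin{remark}
The full conjecture is that all data in $\cH^{s_c}$ scatter when $\frac12\le s_c<1$. We fall short of it in two ways: we do not reach the conformal power, and we do not remove the condition on the low frequencies. Also, our bound on the $L^q$ norm depends on the data and not only on their norm.
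\end{remark}

\subsection{Outline of previous results}
The local and small data theory in $\cH^{s_c}$ is due to Lindblad and Sogge \cite{LS}. Scattering of large solutions for an energy-subcritical pure power has required one of three kinds of hypothesis.

The first is decay at spatial infinity. Data of finite conformal energy scatter \cite{St,GV2}. The weights were lowered by Yang \cite{Y} and Shen \cite{Sh1}, and Dodson \cite{D3} studied nonradial data in a critical $L^1$ based Besov space when $d=3$. The unweighted energy theory of Ginibre and Velo \cite{GV3} does not include subcritical pure powers. For arbitrary finite energy data, scattering outside a fixed light cone is known for certain powers when $d\le5$ \cite{Sh2}.

The second is an a priori bound on the critical norm. Dodson, Lawrie, Mendelson and Murphy \cite{DLMM} proved that such a bound implies scattering when $d=3$ and $3<p<5$.

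The third is radial symmetry \cite{D1,D2,D4,D5}. These papers combine the Fourier truncation method \cite{Bo,KPV} with a Morawetz estimate centered at the origin and with radial Strichartz estimates. Without symmetry, Fourier truncation and the I-method have given global existence at regularities above $s_c$, see \cite{KPV,Sh3}, and \cite{MZF} for the Klein--Gordon equation. For the cubic Schr\"odinger equation in three dimensions, Su and Zhao \cite{SZ} recently reached every regularity above the critical one.

To our knowledge, Theorem \ref{main} is the first large data scattering theorem for \eqref{nlw} with $d\ge4$ and $s_c<1$ that uses none of these hypotheses.

\subsection{Outline of the argument}
As in \cite{D4}, we write $u=v+w$, where $v$ has finite conformal energy and $w$ is small. The difficulty is the cross term $|v|^{p-1}w$. It either acts as a potential in the equation for $w$ or increases the conformal energy of $v$. Since there is no preferred center, we let the solution decide where each option is used.

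The potential $|v|^{p-1}$ has bounded flux through every light cone. Together with a weighted extension estimate of Carbery, Iliopoulou and Wang \cite{CIW}, this shows that the potential is smooth in the sense of Kato \cite{Ka} wherever it is sparse along null hyperplanes. That part is placed in the equation for $w$. Where the potential is dense, an interaction Morawetz estimate bounds the spacetime integral of $|\partial v|^2$, and that part is placed in the equation for $v$. The Morawetz estimate is the Schr\"odinger computation of \cite{CKSTT,TVZ}, carried out in null coordinates. We apply both estimates after a conformal inversion \cite{Ch}, which turns the conformal energy into the ordinary energy and preserves the estimates for $w$ at the level of $\cH^{1/2}$.

Section 2 recalls the local theory. Section 3 proves the weighted Strichartz estimates and Section 4 the Morawetz estimate. Section 5 controls the high frequencies of $u$ for all time. Section 6 proves scattering.

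\section{Strichartz estimates and small data results}
Write $F(u)=|u|^{p-1}u$, $G(u)=\frac{|u|^{p+1}}{p+1}$, $\Box=\partial_t^2-\Delta$, $\partial=(\partial_t,\nabla)$ and $E(u[t])=\int\frac12|\partial u|^2+G(u)\,dx$. Put
\[
\kappa=2-2s_c,\qquad r=\frac{p+1}{p-1}=\frac{d+\kappa}2,\qquad q_0=\frac{2(d+1)}{d-1}.
\]
Then $2<q_0<p+1<q$ and $\frac{p-1}q+\frac2{q_0}=1$. The hypothesis of Theorem \ref{main} says that $\kappa>0$ and $\kappa+\frac\kappa d<\frac12$. We may therefore fix $\beta$ with
\begin{equation}\label{beta}
\frac\kappa d<\beta<\min\Big\{\frac1d,\ \frac12-\kappa\Big\}.
\end{equation}
Implicit constants, and the small constants $c>0$, depend only on $d$ and $p$. The norm $\|\cdot\|_m$ is the spacetime $L^m$ norm. We write $\phi^h(t,x)=\phi(t,x+h)$ and $\delta_h\phi=\phi^h-\phi$. The Littlewood--Paley pieces are $\phi_\lambda=P_\lambda\phi$, and $P=P_{\le1}$.

The estimate of Strichartz \cite{Str} is
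\begin{equation}\label{str}
\|\phi\|_S:=\|\phi\|_{q_0}+\sup_t\|\phi[t]\|_{\cH^{1/2}}\lesssim\|\phi[t_0]\|_{\cH^{1/2}}+\|\Box\phi\|_{q_0'}.
\end{equation}
By Bernstein's inequality and the Littlewood--Paley theorem,
\begin{equation}\label{emb}
\|\phi\|_q^2\lesssim\sum_\lambda\lambda^{2s_c-1}\|\phi_\lambda\|_S^2 .
\end{equation}
The kernel of $P_\lambda$ has mean zero, so $P_\lambda F(u)$ is an average of the differences $\delta_hF(u)$ with $|h|\lesssim\lambda^{-1}$, up to rapidly decaying tails. Hence
\[
\|P_\lambda F(u)\|_{q_0'}\lesssim\|u\|_q^{p-1}\sum_\nu\min(1,\nu/\lambda)\|u_\nu\|_{q_0}.
\]
Also $\|F(u)-F(u')\|_{q_0'}\lesssim(\|u\|_q+\|u'\|_q)^{p-1}\|u-u'\|_{q_0}$. These estimates give the following standard facts, see \cite{LS}.

\begin{proposition}\label{local}
Data in $\cH^{s_c}$ give a unique maximal solution, which has finite speed of propagation. The solution extends past any finite time up to which its $L^q$ norm is finite.

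Suppose that $\|u\|_{L^q(I\times\R^d)}<\infty$, $0\in I$ and $u[0]\in\cH^\sigma$. Then $\|u\|_S<\infty$ on $I$ if $\sigma=\frac12$, and $\sum_\lambda\lambda^{2\sigma-1}\|u_\lambda\|_S^2<\infty$ on $I$ if $\frac12<\sigma\le1$. If $I=\R$, then $u$ scatters in $\cH^\sigma$.
\end{proposition}

We also use the Christ--Kiselev lemma \cite{CK}: a bounded integral operator from $L^a_t$ to $L^b_t$ with $a<b$ remains bounded when its kernel is restricted to $t'<t$.

\section{Weighted Strichartz estimates}
\subsection{Sets of bounded flux}
\begin{definition}
A function $\cP\ge0$ on $\R^{1+d}$ has \emph{flux at most $m$} if
\[
\iint_{||t-t_0|-|x-x_0||\le\varrho}\cP\,dx\,dt\le m\varrho\qquad\text{for all }(t_0,x_0)\text{ and all }\varrho>0 .
\]
A set has flux at most $m$ if its indicator function does.
\end{definition}

For $X\subset\R^{1+d}$, let $k(X,\mu)$ be the best constant in
\[
\|e^{\pm it|\nabla|}g\|_{L^2(X)}^2\le k(X,\mu)\|g\|_{\dot H^{1/2}}^2,\qquad\operatorname{supp}\hat g\subset\{\mu/2\le|\xi|\le2\mu\},
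\]
and let $k(X)=\sup_\mu k(X,\mu)$. Let $\Delta_+$ be spacetime convolution with $e^{it|\nabla|}|\nabla|^{-1}$, and let $\Box^{-1}$ be the retarded inverse of $\Box$. Both are sums, over dyadic $\mu,T>0$, of operators $A_{\mu,T}$ given by convolution with
\[
\chi(t/T)\,e^{\pm it|\nabla|}|\nabla|^{-1}\psi(\nabla/\mu).
\]
Here $\chi$ and $\psi$ are fixed smooth functions with compact support away from the origin.

\begin{lemma}\label{pieces}
Let $X,X'$ have flux at most $m,m'$, and put $\bar m=\sqrt{mm'}$. Then, on $L^2$,
\begin{align}
\|1_XA_{\mu,T}1_{X'}\|&\lesssim B_{\mu,T}:=\min\big\{T/\mu,\ \bar m\mu^{d-2}\langle\mu T\rangle^{-\frac{d-1}2}\big\},\label{schur}\\
\|1_XA_{\mu,T}1_{X'}\|&\lesssim\big(k(X)k(X')\big)^{1/2}.\label{factor}
\end{align}
Moreover, for $0<\eta\le1$,
\begin{equation}\label{sums}
\sum_TB_{\mu,T}\lesssim(\bar m/\mu)^{\frac2{d+1}},\qquad\sum_{\mu,T}B_{\mu,T}^\eta\lesssim_\eta\bar m^{2\eta/d}.
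\end{equation}
In particular, $k(X,\mu)\lesssim(m/\mu)^{2/(d+1)}$ and $k(X)\lesssim m^{2/d}$.
\end{lemma}

\begin{proof}
The bound $T/\mu$ follows from Plancherel's theorem. By stationary phase, the kernel of $A_{\mu,T}$ is
\[
O_M\big(\mu^{d-1}\langle\mu T\rangle^{-\frac{d-1}2}\langle\mu(|t|-|x|)\rangle^{-M}\big)
\]
for every $M$. The last factor, centered at any point, has integral $O(m/\mu)$ over $X$. Schur's test now gives \eqref{schur}.

For \eqref{factor}, write $\chi((t-t')/T)$ as a superposition of products $e^{i\lambda t}e^{-i\lambda t'}$. For each product, the operator factors through free waves.

Since $B_{\mu,T}\le\min\{T/\mu,\ \bar m\mu^{-1}(T/\mu)^{-(d-1)/2}\}$, the first sum in \eqref{sums} is geometric. For the second, rescale so that $\bar m=1$. The sum over $T$ is then $O(\mu^{-2\eta/(d+1)})$ when $\mu\ge1$, and $O(\mu^{(d-2)\eta}\log(2/\mu))$ when $\mu\le1$. The bounds on $k$ follow by $TT^*$.
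\end{proof}

From now on $\eta>0$ is a fixed small number, depending on $d$ and $p$.

\begin{definition}
A weight $W\ge0$ is \emph{admissible} if $W\le\sum_i\alpha_i1_{X_i}$, where $X_i$ has flux at most $m_i$ and
\begin{equation}\label{adm}
\sum_i\big(\alpha_i\,k(X_i)^{1-\eta}m_i^{2\eta/d}\big)^{1/2}\lesssim1 .
\end{equation}
\end{definition}

It suffices that $\sum_i(\alpha_im_i^{2/d})^{1/2}\lesssim1$. Translates of admissible weights are admissible, and so are sums of boundedly many of them.

\begin{lemma}\label{kato}
If $W$ is admissible, then $W^{1/2}\Delta_+W^{1/2}$ and $W^{1/2}\Box^{-1}W^{1/2}$ have norm $O(1)$ on $L^2$. For any weight with these two bounds, if $|\Box\phi|\le W^{1/2}g_1+g_2$ on $[t_0,t_1]\times\R^d$, then on that slab
\begin{equation}\label{wstr}
\|W^{1/2}\phi\|_2+\|\phi\|_S\lesssim\|\phi[t_0]\|_{\cH^{1/2}}+\|g_1\|_2+\|g_2\|_{q_0'}.
\end{equation}
\end{lemma}

\begin{proof}
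Take the geometric mean of \eqref{schur} and \eqref{factor}, with weights $\eta$ and $1-\eta$. Sum in $\mu,T$ using \eqref{sums}, and then over pairs of sets using \eqref{adm}. This proves the operator bounds.

The bound for $\Delta_+$ gives $\|W^{1/2}\phi\|_2\lesssim\|\phi[t_0]\|_{\cH^{1/2}}$ for free waves. The bound for $\Box^{-1}$ gives the contribution of $g_1$ to $\|W^{1/2}\phi\|_2$. The remaining terms follow from \eqref{str}, duality and the Christ--Kiselev lemma, since $q_0'<2<q_0$.
\end{proof}

\subsection{Sparse sets}
To a unit vector $\nu$ we attach the null vector field $L=\partial_t+\nu\cdot\nabla$ and the coordinates $(\tau,t,y)$. Here $\tau=t-\nu\cdot x$, and $y\in\R^{d-1}$ is the component of $x$ orthogonal to $\nu$. Then $dt\,dx=d\tau\,dt\,dy$.

A set $X$ is \emph{$\Theta$-sparse for $L$} if, for every $\tau$ and every ball $B\subset\R^{d-1}$ of radius $\varrho\ge1$,
\[
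|\{(t,y):(\tau,t,y)\in X,\ y\in B\}|\le\Theta\varrho .
\]
Fix null fields $L_1,\dots,L_{d+2}$ of this form, any $d+1$ of which are linearly independent.

We use the following consequence of the refined decoupling inequality of \cite{GIOW}.

\begin{theorem}[{\cite[Theorem 1.2]{CIW}}]\label{ciw}
Let $\Sigma\subset\R^d$ be a compact patch of a strictly convex $C^2$ hypersurface with nonvanishing Gaussian curvature, and let $d\sigma$ be its surface measure. For every $\eta>0$, $T\ge1$, $g\in L^2(\Sigma)$ and weight $b\ge0$,
\[
\int_{B_T}|\widehat{g\,d\sigma}|^2\,b\le C_{\eta,\Sigma}\,T^\eta\sup_{\mathcal T}\Big(\int_{\mathcal T}b^{\frac{d+1}2}\Big)^{\frac2{d+1}}\|g\|_{L^2}^2 .
\]
The supremum is over tubes of length $T$ and radius $T^{1/2}$ that are parallel to a normal of $\Sigma$.
\end{theorem}

\begin{lemma}\label{sparse}
Suppose that $X$ has flux at most $m$ and is $\Theta$-sparse for two different fields $L_i$. Then
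\[
k(X)\lesssim(\Theta m)^{\frac{2(1-\eta)}{2d-1}}m^\eta+m^{\frac2{d+1}} .
\]
\end{lemma}

\begin{proof}
Frequencies $\mu\ge1$ are covered by Lemma \ref{pieces}, so let $\mu\le1$. We first show that, for a time interval $J$ of length $T\ge1/\mu$,
\begin{equation}\label{loc}
k\big(X\cap(J\times\R^d),\mu\big)\lesssim(\mu T)^\eta\big(\Theta T^{3/2}\mu^{-1/2}\big)^{\frac2{d+1}} .
\end{equation}
Rescale so that $\mu=1$. This replaces $\Theta$ by $\Theta\mu^{d-1}$ and keeps the sparseness condition for all radii $\varrho\ge1$.

Divide $J\times\R^d$ into cubes $Q$ of side $T$. The frequency localized propagator decays rapidly for $|x|\ge4T$, so it suffices to prove the bound with $X\cap Q$ in place of $X$. (The tails are handled by H\"older's inequality and $|X\cap Q|\lesssim\Theta T^2$.) By conjugation we may consider $\phi=e^{it|\nabla|}g$. Since two directions $\nu$ are available, a partition of unity lets us assume that $\zeta:=|\xi|+\nu\cdot\xi\sim1$ on the support of $\hat g$, for a direction in which $X$ is sparse. Changing variables,
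\[
\phi=\int e^{it\zeta-i\tau\zeta/2}\phi_\zeta(\tau,y)\,d\zeta,\qquad
\phi_\zeta=\int_{|\xi'|\lesssim1}e^{iy\cdot\xi'+i\tau|\xi'|^2/(2\zeta)}g_\zeta(\xi')\,d\xi',
\]
where $\int\|g_\zeta\|_{L^2}^2\,d\zeta\sim\|g\|_{L^2}^2$.

Let $\ell(\tau,y)=|\{t:(\tau,t,y)\in X\cap Q\}|$ and $b=\min(1,\ell)$. By Bernstein's inequality and Plancherel's theorem in $t$,
\[
\iint_{X\cap Q}|\phi|^2\lesssim\int d\zeta\iint b\,|\phi_\zeta|^2\,d\tau\,dy .
\]
After replacing $\tau$ by $\tau/\zeta$, each $\phi_\zeta$ is an extension from a fixed patch of a paraboloid in $\R^d$. The normals to this patch have bounded slope over the $\tau$ axis. So a tube $\mathcal T$ has length $O(T)$ in $\tau$, and its sections lie in balls of radius $O(T^{1/2})$. Therefore
\[
\int_{\mathcal T}b^{(d+1)/2}\le\int_{\mathcal T}\ell\lesssim\Theta T^{3/2},
\]
and Theorem \ref{ciw} gives \eqref{loc}.

Now estimate $k(X,\mu)$ by $TT^*$. Use the pieces $A_{\mu,T}$ with $T\ge1/\mu$, where the first piece includes all times $|t|\lesssim1/\mu$. Each piece connects only neighboring time intervals of length $T$, so the proof of \eqref{factor} bounds it by the right side of \eqref{loc}. Put $\theta=T/\mu$. Together with \eqref{schur}, the piece is bounded by each of
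\[
a_1=\theta,\qquad(\mu T)^\eta a_2=(\mu T)^\eta(\Theta\mu\theta^{3/2})^{\frac2{d+1}},\qquad a_3=m\mu^{-1}\theta^{-\frac{d-1}2}.
\]
We have $a_1^{(d-4)/2}a_2^{(d+1)/2}a_3=\Theta m$, and the exponents are nonnegative with sum $d-\frac12$. So the piece is $O((\mu T)^\eta(\Theta m)^{2/(2d-1)})$. It is also $O(a_3)$, and $a_3\le m(\mu T)^{-3/2}$. Take the geometric mean of these two bounds, with weights $1-\eta$ and $\eta$, and sum in $T$.
\end{proof}

\subsection{Splitting the potential}
Let $\omega\ge0$ and $\varpi\ge1$ be functions on $\R^{1+d}$, and put $W=\varpi^2\omega$. Let $\cP\ge\varpi^{d+1}\omega^r$, and let $\mathfrak t$ be a real function, which will be a time coordinate. In the coordinates $z=(\tau,t,y)$ attached to $L_i$, define
\begin{equation}\label{Phi}
\Phi_i(z)=\iint_{\mathfrak t(\tau,t',y')\le\mathfrak t(z)}\frac{\cP(\tau,t',y')}{\langle y-y'\rangle}\,dt'\,dy' .
\end{equation}
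The \emph{dense set} $\cD$ consists of the points where $\omega>0$ and where $\Phi_i\ge W^{1-\beta}$ for at least $d+1$ indices $i$. By the choice of the $L_i$, every function $\phi$ satisfies
\begin{equation}\label{dense}
W^{1-\beta}|\partial\phi|^2\lesssim\sum_i\Phi_i|L_i\phi|^2\qquad\text{on }\cD .
\end{equation}

\begin{proposition}\label{split}
Suppose that $\varpi^{d+1}\omega^r$ has flux $O(1)$. Then $W1_{\{\omega\ge1\}}$ is admissible. If also $\omega\lesssim1$, then $W^{1+\beta}+W1_{\cD^c}$ is admissible.
\end{proposition}

\begin{proof}
Let $X_{j,l}=\{\omega\sim2^{-j},\ \varpi\sim2^l\}$, where $l\ge0$. On this set $W\sim\alpha:=2^{2l-j}$, and the set has flux $O(m)$ with $m:=2^{jr-l(d+1)}$. Since $2r=d+\kappa$,
\begin{equation}\label{levels}
\alpha m^{\frac2d}=2^{\frac{j\kappa-2l}d},\qquad\alpha m^{\frac2{d+1}}=2^{-j\frac{1-\kappa}{d+1}},\qquad\alpha m\le2^{j(r-1)}.
\end{equation}
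The first quantity decays geometrically on $j\le0$, $l\ge0$, which proves the first claim. If $\omega\lesssim1$, then $j\ge-O(1)$. In that range
\[
\alpha^{1+\beta}m^{2/d}=2^{-j(\beta-\kappa/d)}\,2^{-2l(1/d-\beta)}
\]
decays geometrically by \eqref{beta}. So $W^{1+\beta}$ is admissible.

The set $X_{j,l}\setminus\cD$ is a union of boundedly many sets $X$, on each of which $\Phi_i\lesssim\alpha^{1-\beta}$ for two indices $i$. Fix such an $i$, a value of $\tau$, and a ball $B$ of radius $\varrho\ge1$. Let $X'$ be the part of $X$ in this null hyperplane with $y\in B$. On $X'$ we have $\cP\gtrsim m^{-1}$. Evaluating \eqref{Phi} at points of $X'$ where $\mathfrak t$ approaches its supremum gives $m^{-1}|X'|\varrho^{-1}\lesssim\alpha^{1-\beta}$. So $X$ is $O(\Theta)$-sparse for two fields, with $\Theta=m\alpha^{1-\beta}$. Furthermore,
\[
\alpha^{\frac{2d-1}2}\,\Theta m=2^{-j(\frac12-\kappa-\beta)}\,2^{-l(1+2\beta)} .
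\]
By Lemma \ref{sparse}, \eqref{beta} and \eqref{levels}, we get $\alpha k(X)\lesssim2^{-cj}$, where $c>0$ does not depend on $\eta$ once $\eta$ is small. Therefore
\[
\alpha\,k(X)^{1-\eta}m^{2\eta/d}\lesssim2^{-cj(1-\eta)}\,2^{\eta(j\kappa-2l)/d},
\]
and \eqref{adm} holds.
\end{proof}

\section{Energy flux and Morawetz estimates}
Let $I=[t_1,t_2]$. Suppose that $v$ has finite energy, is compactly supported or rapidly decreasing in $x$, and solves
\[
\Box v+\gamma(t,x)F(v)=f\qquad\text{on }I\times\R^d,
\]
where $\gamma\ge0$ is bounded. Suppose that
\begin{equation}\label{cE}
\int\big(|\partial v|^2+\gamma|v|^{p+1}\big)(t_1)\,dx+\iint_{I\times\R^d}\big(|f||\partial v|+|\partial\gamma||v|^{p+1}\big)\lesssim\cE .
\end{equation}
For a null field $L$ with coordinates $(\tau,t,y)$, define
\[
\Psi(\tau,y)=\int_I\int\frac{|Lv(\tau,t',y')|^2}{\langle y-y'\rangle}\,dy'\,dt' .
\]
We regard $\Psi$ as a function on spacetime.

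\begin{proposition}\label{mor}
The energy of $v$ at each time, the flux of $1_I\gamma|v|^{p+1}$, and $\|\Psi\|_\infty$ are all $O(\cE)$. Moreover,
\begin{equation}\label{morest}
\cJ:=\sup_h\iint\Big(\Psi^h\gamma|v|^{p+1}+\cE^{-3}(\Psi^h)^4v^2\Big)\lesssim\cE^2+\sup_h\iint\Psi^h|v||f| ,
\end{equation}
where the integrals are over $I\times\R^d$.
\end{proposition}

\begin{proof}
Let $\varphi:\R^d\to I$ be 1-Lipschitz. Integrating the energy identity over $t_1\le t\le\varphi(x)$ gives
\[
\int\Big(\tfrac12|\nabla v+v_t\nabla\varphi|^2+\tfrac12(1-|\nabla\varphi|^2)v_t^2+\gamma G(v)\Big)(\varphi(x),x)\,dx\lesssim\cE .
\]
Take $\varphi$ to be a constant, a truncated light cone, or a truncated null hyperplane. This gives the energy and flux bounds, and also
\begin{equation}\label{nullflux}
\sup_\tau\int_I\int\big(|Lv|^2+|\nabla_yv|^2\big)\,dy\,dt\lesssim\cE .
\end{equation}
The bound on $\Psi$ follows.

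In the coordinates $(\tau,t,y)$, the field $L$ is differentiation in $t$. With $\underline L=L+2\partial_\tau$, the equation reads $L\underline Lv-\Delta_yv+\gamma F(v)=f$. Let $k,l$ index the $y$ variables, with repeated indices summed. Direct computation gives
\begin{gather*}
\partial_\tau(Lv)^2-\partial_k(Lv\,\partial_kv)=-L\big(\tfrac12(Lv)^2+\tfrac12|\nabla_yv|^2+\gamma G\big)+fLv+G\,L\gamma,\\
\partial_\tau(Lv\,\partial_kv)-\partial_l(\partial_kv\,\partial_lv)-\partial_k\mathcal L=-L\big((Lv+\partial_\tau v)\partial_kv\big)+f\partial_kv+G\,\partial_k\gamma,
\end{gather*}
where
\begin{align*}
\mathcal L&=\tfrac12Lv\,\underline Lv-\tfrac12|\nabla_yv|^2-\gamma G\\
&=\tfrac{p-1}{2(p+1)}\gamma|v|^{p+1}-\tfrac14\Delta_y(v^2)+\tfrac12L(v\underline Lv)-\tfrac12vf .
\end{align*}
Define functions of $(\tau,y)$ by
\[
\rho=\int_I(Lv)^2\,dt,\quad j_k=-\int_ILv\,\partial_kv\,dt,\quad\Pi_{kl}=\int_I\partial_kv\,\partial_lv\,dt,\quad\pi=\int_I\mathcal L\,dt .
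\]
Integrating the identities in $t$,
\[
\partial_\tau\rho+\partial_kj_k=e_0,\qquad\partial_\tau j_k+\partial_l\Pi_{kl}+\partial_k\pi=e_k .
\]
By \eqref{cE} and the energy bound at $t_1$ and $t_2$, the errors $e_0,e_k$ are $O(\cE)$ in $L^1_{\tau,y}$.

Let
\[
a(y)=\sum_{n\ge0}2^{-n}\big(\sqrt{4^n+|y|^2}-2^n\big).
\]
This function is convex, $|\nabla a|\le2$, and $\Delta a\sim\langle y\rangle^{-1}$. In $\R^{d-1}$,
\[
-\Delta^2\langle y\rangle=\frac{(d-2)(d-4)}{\langle y\rangle^3}+\frac{6(d-4)}{\langle y\rangle^5}+\frac{15}{\langle y\rangle^7}.
\]
Since $d\ge4$, rescaling and summing gives $-\Delta^2a\gtrsim\langle y\rangle^{-4}$.

Let primed quantities refer to the translate $v'=v^h$, evaluated at $y'$, and set
\[
M(\tau)=\iint\nabla a(y-y')\cdot(j\rho'-\rho j')\,dy\,dy' .
\]
Then
\[
\frac{dM}{d\tau}=\iint\Big(a_{kl}\big(\Pi_{kl}\rho'+\rho\Pi'_{kl}-2j_kj'_l\big)+\Delta a\,(\pi\rho'+\rho\pi')\Big)\,dy\,dy'+e(\tau).
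\]
The term $e$ contains the errors $e_0,e_k$, so $\int|e|\,d\tau\lesssim\cE^2$ by \eqref{nullflux}. The term containing $a_{kl}$ is nonnegative, because it is the integral of $a_{kl}\xi_k\xi_l$ with $\xi=Lv'\,\nabla_yv-Lv\,\nabla_yv'$. Also, $M(\tau)\to0$ as $\tau\to\pm\infty$.

Now integrate in $\tau$ and insert the second formula for $\mathcal L$ into $\pi$. Its first term gives the first term of \eqref{morest}. Its second term gives $\iint v^2\,(\rho'*\langle y\rangle^{-4})$. This controls the second term of \eqref{morest}, since $(\Psi^h)^4\lesssim\cE^3\rho'*\langle y\rangle^{-4}$ by H\"older's inequality. Its third term contributes at most
\[
C\sum_{t=t_1,t_2}\int\Psi^h|v||\underline Lv|\,dx\lesssim\cE^2,
\]
by Hardy's inequality in $y\in\R^{d-1}$ and \eqref{nullflux}. Its last term gives the error in \eqref{morest}. The contribution of $\rho\pi'$ is the same, with $h$ replaced by $-h$.
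\end{proof}

\begin{remark}\label{reg}
The proof uses the local identities only in the sense of distributions. In Section 5 the solution is $C^2$. In Section 6 it is the conformal image of a solution to $\Box v+F(v)=f\in L^1_tL^2_x$ with finite $\cH^1$ Strichartz norms. There the identities follow by mollifying in $x$ at scale $\delta$, in the original coordinates. Indeed, $\|\partial v_\delta\|_{q_0}=O(\delta^{-1/2})$ and $\|F(v)_\delta-F(v_\delta)\|_{q_0'}=o(\delta^{1/2})$. In that section $\gamma$ also jumps across two spacelike hypersurfaces, and $\partial\gamma$ is understood as a measure.
\end{remark}

\section{The high frequencies}
Write $U=Pu$ and $\uh=u-U$. From now on $\epsilon>0$ is sufficiently small, depending only on $d$ and $p$.

\begin{theorem}\label{high}
Suppose that $u[0]\in\cH^{s_c}$ has compact support and that
\begin{equation}\label{small}
E(U[0])\le\epsilon^2,\qquad\|\uh[0]\|_{\cH^{s_c}}\le\epsilon .
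\end{equation}
Then $u$ exists for all $t\ge0$, and on $[0,\infty)\times\R^d$,
\[
\sup_tE(U[t])\lesssim\epsilon^2,\qquad\|\uh\|_{q_0}+\|\uh\|_q\lesssim\epsilon .
\]
\end{theorem}

\begin{proof}
Since $u(t)$ has compact support, $U$ is $C^2$ in time with values in the Schwartz space. It solves
\[
\Box U+F(U)=f:=(1-P)F(U)-P\big(F(u)-F(U)\big).
\]
Let $I=[0,T]$ lie in the interval of existence, and make the bootstrap assumption
\begin{equation}\label{boot1}
\iint_{I\times\R^d}|f||\partial U|\le\epsilon^2,\qquad\|\uh\|_{L^q(I\times\R^d)}\le\epsilon^{1/2}.
\end{equation}
Proposition \ref{mor} applies with $\gamma=1$ and $\cE=\epsilon^2$. Put $\omega=\epsilon^{-2/r}|U|^{p-1}1_I$. Then $\omega^r$ has flux $O(1)$, and $\omega\lesssim1$ by Bernstein's inequality.

\emph{Step 1: function spaces.} On $I\times\R^d$ define
\[
\|\phi\|_Y=\|\phi\|_{q_0}+\sup_h\|(\omega^h)^{1/2}\phi\|_2,
\]
and let $Y'$ be the dual norm. Both are lattice norms, invariant under spatial translations, and
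\begin{equation}\label{mult}
\|\omega^h\phi\|_{Y'}\le\|\phi\|_Y,\qquad\|V\phi\|_{Y'}\le\|V\|_{\frac{d+1}2}\|\phi\|_Y .
\end{equation}
The set $\{\omega\sim2^{-j}\}$ has flux $O(2^{jr})$, and $2r<d+1$. So we can sum \eqref{schur} over $T$ and then over the level sets of $\omega^h$ and $\omega^{h'}$. This shows that the propagators at frequency $\mu$, retarded or not, have norm $O(\mu^{-2/(d+1)})$ when multiplied on the two sides by $(\omega^h)^{1/2}$ and $(\omega^{h'})^{1/2}$. Arguing as in Lemma \ref{kato},
\begin{equation}\label{lin}
\|\phi_\mu\|_Y+\mu^{-1}\|\partial\phi_\mu\|_Y+\|\phi_\mu\|_S\lesssim\big(1+\mu^{-\frac2{d+1}}\big)\big(\|\phi_\mu[0]\|_{\cH^{1/2}}+\|P_\mu\Box\phi\|_{Y'}\big).
\end{equation}
Put
\[
Z^2=\sum_{\lambda\ge2}\lambda^{2s_c-1}\big(\|u_\lambda\|_Y+\|u_\lambda\|_S\big)^2,\qquad\cN=Z+\|\partial U\|_Y .
\]
These are finite by Proposition \ref{local}, since $\omega\in L^{(d+1)/2}$ for finite $T$. By \eqref{emb}, $\|\uh\|_Y+\|\uh\|_q\lesssim Z$. We will show that $\cN\lesssim\epsilon$.

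\emph{Step 2: the estimate for $Z$.} We have $|u|^{p-1}\lesssim\epsilon^{2/r}\omega+|\uh|^{p-1}$. By \eqref{boot1} and \eqref{mult},
\[
\|\delta_hF(u)\|_{Y'}\lesssim\epsilon^c\|\delta_hu\|_Y\lesssim\epsilon^c\Big(|h|\|\partial U\|_Y+\sum_{\nu\ge2}\min(1,\nu|h|)\|u_\nu\|_Y\Big).
\]
Average this against the kernel of $P_\lambda$ and apply \eqref{lin}. Since $0<s_c-\frac12<1$, Schur's test gives
\begin{equation}\label{Z}
Z\lesssim\epsilon+\epsilon^c\cN .
\end{equation}
Let $K$ be the kernel of $P$. Then
\begin{equation}\label{fpt}
|f|\lesssim\int|K(h)|\big(|U|^{p-1}+|U^h|^{p-1}\big)|\delta_hU|\,dh+|K|*\big(|U|^{p-1}|\uh|+|\uh|^p\big),
\end{equation}
and the same estimates give
\begin{equation}\label{fY}
\|f\|_{Y'}+\|F(u)-F(U)\|_{Y'}\lesssim\epsilon^c\cN .
\end{equation}

\emph{Step 3: the Morawetz estimate.} For $g\ge0$ and $0<\delta<1$, Young's inequality gives
\begin{gather*}
|U||U^h|^{p-1}g\le\delta\big(|U|^{p+1}+|U^h|^{p+1}\big)+\delta^{-1}|U^h|^{p-1}g^2,\\
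|U|\,g^p\le\delta|U|^{p+1}+C_\delta\,g^{p+1}.
\end{gather*}
Insert these in \eqref{fpt}. Use $\Psi\lesssim\epsilon^2$ and $\|\uh\|_{p+1}^{p+1}\le\|\uh\|_q^{p-1}\|\uh\|_{q_0}^2$. The error in \eqref{morest} is then $O(\delta\cJ+C_\delta\epsilon^{2+c}\cN^2)$. As $\cJ$ is finite, $\cJ\lesssim\epsilon^4+\epsilon^{2+c}\cN^2$ for each field $L_i$.

Define $\Phi_i$ and $\cD$ with $\varpi=1$, $\cP=\omega^r$ and $\mathfrak t=t$. By \eqref{dense} and Fubini's theorem,
\begin{equation}\label{dense1}
\sup_h\|\omega^{\frac{1-\beta}2}\partial U^h\|_{L^2(\cD)}\lesssim\epsilon+\epsilon^c\cN .
\end{equation}

\emph{Step 4: the estimate for $\partial U$.} By Proposition \ref{split}, $W_*=\omega^{1+\beta}+\omega1_{\cD^c}$ is admissible. Note that $W_*\lesssim\omega\lesssim W_*+\omega^{1-\beta}1_{\cD}$.

Write $U=U_1+U_2$, where $U_1[0]=0$ and $\Box U_1=-P(F(u)-F(U))$. By \eqref{lin} and \eqref{fY},
\[
\|\partial U_1\|_Y\lesssim\sum_{\mu\le2}\mu^{1-\frac2{d+1}}\epsilon^c\cN\lesssim\epsilon^c\cN .
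\]
The other part satisfies $\Box\,\partial U_2=-P(F'(U)\partial U)$. By Bernstein's inequality and $p+1>\frac{2d}{d-1}$,
\[
\|\partial U_2[0]\|_{\cH^{1/2}}\lesssim\|U[0]\|_{\cH^1}+\|U(0)\|_{L^{p+1}_x}^p\lesssim\epsilon .
\]
Moreover, $|F'(U)\partial U|\lesssim\epsilon^{2/r}W_*^{1/2}g$, where
\[
g=\big(\omega^{1/2}1_{\cD^c}+\omega^{\frac{1-\beta}2}1_{\cD}\big)|\partial U| .
\]
By \eqref{dense1}, $\|g\|_2\lesssim\epsilon+\cN$. The operator $P$ is an average of translations, so we apply \eqref{wstr} with the weights $W_*^h+W_*^{h'}$. This gives
\[
\|\partial U_2\|_{q_0}+\sup_h\|W_*^{1/2}\partial U_2^h\|_2\lesssim\epsilon+\epsilon^c\cN .
\]
Combining the last bound with the bound for $U_1$ and with \eqref{dense1}, we obtain $\|\partial U\|_Y\lesssim\epsilon+\epsilon^c\cN$.

Together with \eqref{Z}, this proves $\cN\lesssim\epsilon$. Hence $\|\uh\|_q\lesssim\epsilon$, and $\iint|f||\partial U|\lesssim\epsilon^{2+c}$ by \eqref{fY}. This improves \eqref{boot1}, which therefore holds on the whole forward interval of existence. Since $q>p+1$, we have $\|u\|_{L^q(I\times\R^d)}\lesssim1+T^{1/q}$. Proposition \ref{local} shows that $u$ is global.
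\end{proof}

\section{Conformal energy and scattering}
\begin{theorem}\label{scat}
Let $u$ be as in Theorem \ref{high}. Suppose that $R\ge1$ and that there are $v_0,v_1\in C_0^\infty(\{|x|<R\})$ with
\begin{equation}\label{data}
E(v_0,v_1)\le\epsilon^2,\qquad\|u[0]-(v_0,v_1)\|_{\cH^{1/2}}\le\epsilon .
\end{equation}
Then $\|u\|_{L^q([0,\infty)\times\R^d)}^q\lesssim R$.
\end{theorem}

Translate in time so that the data are given at $t=2R$, and let
\[
\Omega=\{t\ge2R,\ |x|\le t-R\}.
\]

\subsection{The inversion}
On the cone $\{|x|<t\}$ put\[
\varpi=\frac{t^2-|x|^2}{R^2},\qquad\tilde z=(\tilde t,\tilde x)=\varpi^{-1}(-t,x),\qquad\tilde\phi=\varpi^{\frac{d-1}2}\phi .
\]
The map $z\mapsto\tilde z$ is conformal and preserves the time orientation. We identify points with their images, and use a tilde for derivatives in the new coordinates. Then
\[
d\tilde z=\varpi^{-(d+1)}dz,\qquad\tilde\Box\tilde\phi=\varpi^{\frac{d+3}2}\Box\phi .
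\]
On $\Omega$ we have $\varpi\ge1$ and $-R\le\tilde t<0$.

The kernel of $\Delta_+$ is a multiple of $(|x|^2-(t+i0)^2)^{-(d-1)/2}$. The kernel of $\Box^{-1}$ is its imaginary part, restricted to the forward cone. The inversion divides the Minkowski interval between $z$ and $z'$ by $\varpi(z)\varpi(z')$. Consequently, for a weight $V$ supported in $\Omega$, the operators $V^{1/2}\Delta_+V^{1/2}$ and $V^{1/2}\Box^{-1}V^{1/2}$ are unitarily equivalent to the corresponding operators for $\varpi^2V$ in the new coordinates. We conclude:
\begin{equation}\label{transfer}
\text{if $\varpi^2V$ is admissible in the coordinates $\tilde z$, then \eqref{wstr} holds for $V$.}
\end{equation}

\subsection{The decomposition}
By Theorem \ref{high} and Bernstein's inequality, $|U|\lesssim\epsilon^{2/(p+1)}$. In particular $|U|\le1$. Put
\[
\omega=\epsilon^{-2/r}|U|^{p-1}1_\Omega\lesssim1,\qquad W=\varpi^2\omega,\qquad\cP=\varpi^{d+1}\omega^r .
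\]
Define $\Phi_i$ and $\cD\subset\Omega$ by \eqref{Phi} in the coordinates $\tilde z$, taking for $\mathfrak t$ the original time $t$. They depend only on $u$.

Let $\chi$ be smooth, with $0\le\chi\le1$, equal to $1$ on $[-\frac18,\frac18]$, and supported in $[-\frac14,\frac14]$. We define $v$, and $w=u-v$, by
\begin{equation}\label{veq}
\begin{gathered}
\Box v+F(v)=f:=-\zeta\,\big(F(u)-F(v)\big),\qquad v[2R]=(v_0,v_1),\\
\zeta=1_{\cD}\,1_{\{|\uh|\le|U|/4\}}\,\chi(w/U).
\end{gathered}
\end{equation}
A cutoff on the ratio of two waves, like the last factor, was used in \cite{D4}.

As a function of $v$, the right side $f$ is Lipschitz with constant $O(|U|^{p-1})$. It is bounded and supported in $\Omega$. So the standard energy-subcritical theory \cite{GV1} gives a global forward solution, supported in $\Omega$, with locally finite $\cH^1$ Strichartz norms. The function $w$ solves
\begin{equation}\label{weq}
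\Box w=-(1-\zeta)\big(F(u)-F(v)\big),\qquad\|w[2R]\|_{\cH^{1/2}}\le\epsilon .
\end{equation}
Let
\[
\cG=\{U\neq0,\ |\uh|\le|U|/4,\ |w|\le|U|/4\}.
\]
On $\cG$ we have $|u|\sim|v|\sim|U|$, so $\cG\subset\Omega$. With $\tilde f=\varpi^{(d+3)/2}f$,
\begin{equation}\label{fbd}
|\tilde f|\lesssim\epsilon^{2/r}W|\tilde w|\,1_{\cG\cap\cD}.
\end{equation}

\subsection{Proof of Theorem \ref{scat}}
All integrals below are restricted to $2R\le t\le T$, except for those involving the extension in Step 1. We make the bootstrap assumption
\begin{equation}\label{boot2}
\iint|\tilde f||\tilde\partial\tilde v|\,d\tilde z\le\epsilon^2,\qquad\|w\|_{q_0}\le\epsilon^{1/2}.
\end{equation}
Both quantities are finite and continuous in $T$.

\emph{Step 1: the conformal energy.} Extend $\tilde v$ as a free wave to the past of $\{t=2R\}$ and to the future of $\{t=T\}$. On the slab $-2R\le\tilde t\le0$ the extension has compact support and solves
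\[
\tilde\Box\tilde v+\gamma F(\tilde v)=\tilde f,\qquad\gamma=\varpi^{-\frac{(d-1)p-(d+3)}2}\,1_{\{2R\le t\le T\}} .
\]
The values of $\gamma$ away from the support of $\tilde v$ play no role. Note that
\begin{equation}\label{pot}
\gamma|\tilde v|^{p+1}=\varpi^{d+1}|v|^{p+1}\qquad\text{for }2R\le t\le T.
\end{equation}

Near the support of the data, the inversion is bi-Lipschitz, $\varpi\sim1$, and $|\partial\varpi|\lesssim1/R$. Also $\|v_0\|_{L^2}\lesssim R\|\nabla v_0\|_{L^2}$. So the energy of $\tilde v$ at $\tilde t=-2R$ is $O(\epsilon^2)$. The jump of $\gamma$ at $t=2R$ also contributes $O(\epsilon^2)$ to \eqref{cE}.

Away from this jump, $\gamma$ is nonincreasing along all future causal curves, since $p$ exceeds the conformal power. Thus $|\tilde\partial\gamma|\lesssim-\partial_{\tilde t}\gamma$ there. The energy identity and \eqref{boot2} then show that the rest of $\iint|\tilde\partial\gamma||\tilde v|^{p+1}$ is $O(\epsilon^2)$. Proposition \ref{mor} therefore applies to $\tilde v$, with $\cE=\epsilon^2$.

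\emph{Step 2: the estimate for $w$.} Put $\omega_v=\epsilon^{-2/r}|v|^{p-1}$. By \eqref{pot}, $\varpi^{d+1}\omega_v^r$ has flux $O(1)$ in the new coordinates. So does $\varpi^{d+1}\omega^r1_{\cG}$. Apply Proposition \ref{split} to $\omega_v$ and to $\omega1_{\cG}$. By \eqref{transfer}, the estimate \eqref{wstr} holds for
\[
V=\omega_v1_{\{\omega_v\ge1\}}+\omega1_{\cG\setminus\cD}+\varpi^{2\beta}\omega^{1+\beta}1_{\cG}.
\]

We claim that
\begin{equation}\label{wpt}
|\Box w|\lesssim\big(\epsilon^{2/r}V+V_0\big)|w|,\qquad V_0=\min(|w|,1)^{p-1}+|\uh|^{p-1}.
\end{equation}
By \eqref{weq}, it suffices to bound $|u|^{p-1}+|v|^{p-1}$ at points where $\zeta\ne1$. On $\cG\setminus\cD$ it is $O(\epsilon^{2/r}\omega)$. At every other such point, $|U|\le8|w|$ or $|U|\le4|\uh|$. Since $|U|\le1$, this gives $|u|^{p-1}\lesssim V_0$. If $|v|\le1$, then $|v|\le\min(|u|+|w|,1)$ gives $|v|^{p-1}\lesssim V_0$ as well. If $|v|>1$, then $\omega_v\ge1$ and $|v|^{p-1}\le\epsilon^{2/r}V$. This proves \eqref{wpt}.

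Since $\min(|w|,1)^q\le|w|^{q_0}$, Theorem \ref{high} and \eqref{boot2} give $\|V_0\|_{(d+1)/2}\lesssim\epsilon^c$. The norm $\|V^{1/2}w\|_2$ is finite for finite $T$. So \eqref{wstr} gives $\|V^{1/2}w\|_2+\|w\|_{q_0}\lesssim\epsilon$. In particular,
\begin{equation}\label{wbd}
\|w\|_{q_0}+\|W^{\frac{1+\beta}2}\tilde w\|_{L^2(\cG,\,d\tilde z)}\lesssim\epsilon .
\end{equation}

\emph{Step 3: the Morawetz estimate.} Let $\Psi$ and $\cJ$ be the quantities of Proposition \ref{mor} for $\tilde v$ and one of the fields $L_i$. On $\cG$ we have $\epsilon^{2/r}W\tilde v^2\sim\gamma|\tilde v|^{p+1}$. Write
\[
(\Psi^h)^2W^{1-\beta}\tilde v^2=\big(\Psi^hW\tilde v^2\big)^{1-\beta}\big((\Psi^h)^4\tilde v^2\big)^\beta(\Psi^h)^{1-3\beta}.
\]
Since $\beta<\frac13$ and $\Psi\lesssim\epsilon^2$, H\"older's inequality gives
\[
\iint_{\cG}(\Psi^h)^2W^{1-\beta}\tilde v^2\,d\tilde z\lesssim(\epsilon^{-2/r}\cJ)^{1-\beta}(\epsilon^6\cJ)^\beta\epsilon^{2-6\beta}\le\epsilon^{2-2/r}\cJ .
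\]
By \eqref{fbd}, \eqref{wbd} and Cauchy--Schwarz, the error in \eqref{morest} is $O(\epsilon^{2+1/r}\cJ^{1/2})$. As $\cJ$ is finite, $\cJ\lesssim\epsilon^4$.

\emph{Step 4: closing the bootstrap.} Since $|U|\le1$,
\begin{equation}\label{Upt}
|U|^{p+1}\lesssim|v|^{p+1}+N,\qquad N:=\min(|w|,1)^{p+1}+|\uh|^{p+1}.
\end{equation}
By \eqref{wbd} and Theorem \ref{high}, $\iint N\,dz\lesssim\epsilon^2$.

At a point with $t\le T$, the function $\Phi_i$ involves only points with $t\le T$. So \eqref{dense}, Fubini's theorem, \eqref{pot} and \eqref{Upt} give
\[
\iint_{\cD}W^{1-\beta}|\tilde\partial\tilde v|^2\,d\tilde z\lesssim\sum_i\iint\Psi_i\cP\,d\tilde z\lesssim\sum_i\epsilon^{-2}\Big(\cJ_i+\|\Psi_i\|_\infty\iint N\,dz\Big)\lesssim\epsilon^2 .
\]
Here the subscript $i$ refers to the field $L_i$. By \eqref{fbd}, \eqref{wbd} and Cauchy--Schwarz,
\[
\iint|\tilde f||\tilde\partial\tilde v|\,d\tilde z\lesssim\epsilon^{2+2/r}.
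\]
Together with \eqref{wbd}, this improves \eqref{boot2}. Hence all of the above bounds hold for every $T$.

Finally, $\Omega$ lies in a slab of length $R$ in the new coordinates. By \eqref{pot} and the energy bound for $\tilde v$,
\[
\iint|v|^{p+1}\,dz=\iint\gamma|\tilde v|^{p+1}\,d\tilde z\lesssim R\epsilon^2 .
\]
By \eqref{Upt}, $\iint|U|^q\le\iint|U|^{p+1}\lesssim R\epsilon^2$. Since $\|\uh\|_q\lesssim\epsilon$, Theorem \ref{scat} follows. \qed

\subsection{Proof of Theorem \ref{main}}
Let $u[0]\in\cH^{s_c}\cap\cH^{1/2}$. By the Sobolev and Bernstein inequalities and a density argument,
\[
\lambda^{-\kappa}E(P_{\le\lambda}u[0])+\|P_{>\lambda}u[0]\|_{\cH^{s_c}}\to0\qquad\text{as }\lambda\to\infty .
\]
Rescale so that frequency $\lambda$ becomes frequency $1$. In this way we can make $E(Pu[0])$ and $\|(1-P)u[0]\|_{\cH^{s_c}}$ as small as we wish. Then $\|(1-P)u[0]\|_{\cH^{1/2}}$ is small too.

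Let $\chi_0\in C_0^\infty(\{|x|<1\})$ equal $1$ near the origin. For large $R$, the pair $(v_0,v_1)=\chi_0(x/R)Pu[0]$ is as close as we wish to $Pu[0]$, both in $\cH^{1/2}$ and in energy. So we can fix $R$ such that \eqref{small} and \eqref{data} hold with strict inequalities.

The truncated data $\chi_0(x/n)u[0]$ converge to $u[0]$ in $\cH^{s_c}\cap\cH^{1/2}$. For large $n$ they satisfy \eqref{small} and \eqref{data}, with the same $R$ and $(v_0,v_1)$. By Theorem \ref{scat}, the corresponding solutions have $L^q$ norm $O(R^{1/q})$ on $[0,\infty)\times\R^d$. By finite speed of propagation, they agree with $u$ on $\{|x|+t\le cn\}$ for as long as $u$ exists.

Letting $n\to\infty$, the $L^q$ norm of $u$ on its forward interval of existence is $O(R^{1/q})$. The same argument applies backward in time. By Proposition \ref{local}, $u$ is global and scatters as claimed. \qed

\end{document}
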